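\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}

\title[Logarithmic lower bounds for rough operators]{Logarithmic lower bounds at the endpoint for singular integrals and maximal operators with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be homogeneous of degree zero on $\R^d$, and let $T_\Omega$ and $M_\Omega$ be the associated singular integral and maximal operator. Both are known to be of weak type $(1,1)$ for $\Omega\in L\log L(S^{d-1})$. We prove that in high dimensions a positive power of the logarithm is indispensable: if $d\ge 6$ and $\alpha+\beta<\frac12-\frac{2}{d-1}$, there is an odd $\Omega\in L(\log L)^\beta(S^{d-1})$ for which neither operator is of weak type $L(\log L)^\alpha$. We also prove that an average of $K$ directional Hilbert transforms can have weak $(1,1)$ norm at least $(\log K)^{1-\frac{4}{d-1}-o(1)}$. Thus the exponent in the classical upper bound $\log K$ cannot be lowered independently of the dimension, and the same holds for the entropy condition on the kernel of $M_\Omega$.
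\end{abstract}
\maketitle

\section{Introduction}

Let $d\geq 2$, and let $\Omega$ be homogeneous of degree zero on $\R^d$ and integrable on $S^{d-1}$. The rough maximal operator is
$$M_\Omega f(z)=\sup_{r>0}\frac1{r^d}\int_{|y|<r}|\Omega(y)|\,|f(z-y)|\,dy,$$
and, when $\Omega$ has mean value zero, the rough singular integral is
$$T_\Omega f(z)={\rm p.\,v.}\int_{\R^d}\frac{\Omega(y)}{|y|^d}f(z-y)\,dy.$$
The method of rotations of Calder\'on and Zygmund \cite{cz} shows that $M_\Omega$, and $T_\Omega$ for odd $\Omega$, are bounded on $L^p(\R^d)$, $1<p<\infty$, with norm at most $C\|\Omega\|_{L^1(S^{d-1})}$. It says nothing about weak type $(1,1)$, because $L^{1,\infty}$ is not normable. After the planar results of Christ \cite{chr} and Hofmann \cite{hof}, the following theorem was obtained by Christ and Rubio de Francia \cite{crf} for $M_\Omega$, and by Seeger \cite{se} for $T_\Omega$ in all dimensions.

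\begin{theorem}\label{thmknown}
If $\Omega\in L\log L(S^{d-1})$, then $M_\Omega$ is of weak type $(1,1)$. If in addition $\Omega$ has mean value zero, so is $T_\Omega$.
\end{theorem}

Much of the later endpoint theory is built on this theorem. Hu and Tao \cite{ht} used it, together with Seeger's decomposition, to prove an $L\log L$ estimate for the commutators of $T_\Omega$ with ${\rm BMO}$ functions when $\Omega\in L(\log L)^2(S^{d-1})$. For maximal truncations of these operators see \cite{lx,linxue} and the references there.

It is natural to ask how much of the logarithm in Theorem \ref{thmknown} is needed when the $L^p$ theory requires none. Stein asked whether $\Omega\in L^1(S^{d-1})$ suffices for $M_\Omega$, and there is the same question for $T_\Omega$ with odd $\Omega$; see \cite{crf,st93,gs}, and \cite{cj} for a recent account. Weak type $(1,1)$ of $M_\Omega$ is known for kernels of finite entropy, by R. Fefferman \cite{fef}, and for a class defined through Hausdorff content, by Chen and Ji \cite{cj}. Sj\"ogren and Soria \cite{ss} proved it for all integrable kernels when $f$ is radial. Bhojak \cite{bh} showed that $L\log L$ is a sharp size condition for $T_\Omega$ among all kernels giving an $L^2$ bounded operator. That statement does not cover $M_\Omega$ or the class of odd kernels.

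The logarithm may also be placed on the function. Put $\Phi_\alpha(u)=u\log^\alpha({\rm e}+u)$, and let $L(\log L)^\alpha$ be the corresponding Orlicz space. We say that $\mathcal T$ is of weak type $L(\log L)^\alpha$ if
\begin{equation}\label{eqweak}
|\{z\in\R^d:\,|\mathcal Tf(z)|>u\}|\le C\int_{\R^d}\Phi_\alpha\Big(\frac{|f(z)|}{u}\Big)dz
\end{equation}
for all $u>0$ and all bounded $f$ with compact support. For $\alpha=0$ this is weak type $(1,1)$. For $\alpha=1$ it holds for $M_\Omega$, and for $T_\Omega$ with odd kernel, whenever $\Omega\in L^1(S^{d-1})$, by rotations and the convexity of $v\mapsto (v-u)_+$. For the lacunary spherical maximal operator and related singular Radon transforms, Seeger, Tao and Wright \cite{stw} lowered $L\log L$ to $L\log\log L$. One might hope that an iterated logarithm, on the kernel or on the function, is enough here as well. Our main result shows that it is not.

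\begin{theorem}\label{thmmain}
Let $d\geq 6$, and let $\alpha,\beta\ge 0$ satisfy
$$\alpha+\beta<\frac12-\frac{2}{d-1}.$$
Then there is an odd function $\Omega\in L(\log L)^\beta(S^{d-1})$ with the following properties.
\begin{itemize}
\item[\rm (i)] Neither $T_\Omega$ nor $M_\Omega$ is of weak type $L(\log L)^\alpha$.
\item[\rm (ii)] There is a compactly supported $F\ge0$ with $\int\Phi_\alpha(F)<\infty$ such that
$$\limsup_{r\to0}\frac1{r^d}\int_{|y|<r}|\Omega(y)|F(z-y)\,dy=\infty\quad\hbox{for a.e. }z\in[-1,1]^d.$$
\end{itemize}
\end{theorem}

The case $\alpha=\beta=0$ gives a negative answer to Stein's question for $d\geq 6$, but the point of the theorem is the size of the failure. For every $\beta<1/2$, Theorem \ref{thmknown} is false for $L(\log L)^\beta$ in all large dimensions, even for odd kernels.

If a kernel is measured by the number of its directions, our construction reaches the optimal exponent as $d\to\infty$. For $\theta\in S^{d-1}$ let
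$$H_\theta f(z)={\rm p.\,v.}\int_\R f(z-u\theta)\frac{du}{u},\qquad A_{\theta,r}f(z)=\frac1r\int_0^r|f(z-u\theta)|\,du.$$
A lemma of Stein and N. Weiss \cite{sw} states that if $\|g_j\|_{L^{1,\infty}}\le1$, $c_j>0$ and $\sum_jc_j=1$, then
\begin{equation}\label{eqsw}
\Big\|\sum_jc_j|g_j|\Big\|_{L^{1,\infty}}\lesssim 1+\sum_jc_j\log\frac1{c_j}.
\end{equation}
Hence, for a set $V\subset S^{d-1}$ with at most $K$ elements, $K\ge2$, the operators
$$\cH_Vf=\frac1{\#V}\sum_{\theta\in V}H_\theta f,\qquad \cM_Vf=\sup_{r>0}\frac1{\#V}\sum_{\theta\in V}A_{\theta,r}f$$
have weak $(1,1)$ norm $O(\log K)$. This bound ignores the fact that all the summands come from one function $f$, and that in $\cM_V$ they share one radius. Nevertheless it is nearly attained.

\begin{theorem}\label{thmfinite}
Let $d\ge6$. For every large $K$ there is a set $V\subset S^{d-1}$ with at most $K$ elements such that
$$\min\big\{\|\cH_V\|_{L^1\to L^{1,\infty}},\,\|\cM_V\|_{L^1\to L^{1,\infty}}\big\}\gtrsim\Big(\frac{\log K}{\log\log K}\Big)^{1-\frac4{d-1}}.$$
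\end{theorem}

Inequality \eqref{eqsw} also gives a sufficient condition of entropy type, in the spirit of \cite{fef}. Suppose that
\begin{equation}\label{eqblock}
\Omega=\sum_jc_j\frac{\chi_{C_j}}{|C_j|},\qquad \sum_jc_j\log^\gamma\Big({\rm e}+\frac1{c_j}\Big)<\infty,
\end{equation}
where $c_j>0$ and the $C_j$ are spherical caps of radius at most one. The maximal operator of a single normalized cap is dominated by a constant times a linear image of the Hardy--Littlewood operator. So $M_\Omega$ is of weak type $(1,1)$ if $\gamma=1$. No smaller exponent works in all dimensions.

\begin{theorem}\label{thmblock}
Let $d\ge6$ and $0\le\gamma<1-\frac4{d-1}$. There is an $\Omega$ satisfying \eqref{eqblock} for which $M_\Omega$ is not of weak type $(1,1)$.
\end{theorem}

\begin{remark}
Here is the idea of the proof. The slopes of our directions are expansions with $J$ digits, each digit ranging over a lattice cube with $q^{d-1}$ points. The function $f$ is a product of $J$ random lattice patterns, one for each digit, placed on equally spaced hyperplanes. Seen from a typical point, the strings of digits whose lines meet $f$ form a nearly critical branching process with bounded offspring. The $i$-th digit is stretched by a factor $1+R_i^{-1}$. This has no effect at distances much smaller than $R_i$. But on a piece of relative length $q^{-2}$ at distance about $R_i$, it makes all $q^{d-1}$ values of the digit meet the pattern simultaneously. Such a focus has height about $q^{d-3}$ and probability about $q^{1-d}$, and the foci of different digits are almost disjoint as long as $J\le q^{(d-1)/2}$.

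Percolation and branching arguments have been used for unions of tubes by Peres and Solomyak \cite{ps} and by Bateman and Katz \cite{bk}. The strategy of making averages at different scales behave independently goes back at least to the counterexample of Buczolich and Mauldin \cite{bm} for averages along the squares. The passage to almost everywhere divergence by random translations is classical; see \cite{st61}.
\end{remark}

\begin{remark}
We prove nothing for $d\le5$, and we do not decide whether $L(\log L)^\beta$ suffices in Theorem \ref{thmknown} for $M_\Omega$ or for odd kernels when $1/2\le\beta<1$. The exponent in Theorem \ref{thmmain} is half that in Theorem \ref{thmfinite} because each of the $J$ digits must be smaller than the preceding one by a factor exponential in $J$.
\end{remark}

Section 2 contains some formulas for directional operators and a lemma on branching processes. In Section 3 we describe the construction and derive the three theorems from two inequalities, \eqref{eqkeyM} and \eqref{eqkeyH}. These are established in Sections 4 and 5.

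We write $k=d-1$ and denote points of $\R^d$ by $(x,t)$ or $(y,s)$, with $x,y\in\R^k$. The maximum norm on $\R^k$ is $|x|_\infty$, and $\|x\|$ is the distance from $x$ to $\Z^k$ in this norm. The same symbol is used on $\R^k/\Z^k$ and on $\R$. Constants implied by $\lesssim$ and $\approx$ depend only on $d$ and the fixed exponents, unless more is indicated. The symbols $\PP$ and $\E$ denote probability and expectation.

\section{Preliminary results on directional operators and branching processes}

For a probability measure $\mu$ on $S^{d-1}$ and $0<\rho\le\infty$, put
$$\cH_\mu f=\int H_\theta f\,d\mu(\theta),\qquad \cM_\mu^\rho f=\sup_{0<r<\rho}\int A_{\theta,r}f\,d\mu(\theta).$$
Likewise, $M_\Omega^\rho$ denotes $M_\Omega$ with the radii restricted to $r<\rho$.

\begin{lemma}\label{lemcompare}
Let $d\mu=w\,d\theta$. If $\Omega(\theta)=w(\theta)-w(-\theta)$, then $T_\Omega=\cH_\mu$. If $\Omega$ is any kernel with $|\Omega|\ge cw$, then $c\,\cM^\rho_\mu f\le 2^dM^\rho_\Omega f$.
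\end{lemma}

\begin{proof}
For odd $\Omega$, polar coordinates give $T_\Omega=\frac12\int\Omega(\theta)H_\theta\,d\theta$. Since $H_{-\theta}=-H_\theta$, the first claim follows. Polar coordinates also give, for $r<\rho$,
$$c\int\!\!\int_{r/2}^r|f(z-u\theta)|\,du\,d\mu(\theta)\le2^{d-1}rM^\rho_\Omega f(z).$$
Summing this over $r,r/2,r/4,\dots$ proves the second claim.
\end{proof}

Suppose that $\mu$ is supported in $\{\theta_d\ge1/2\}$, and let $\nu$ be its image under the slope map $\theta\mapsto\omega=(\theta_1,\dots,\theta_k)/\theta_d$. Let $f\geq0$ be bounded with compact support. The substitution $s=t-u\theta_d$ shows that
\begin{equation}\label{eqslopeM}
\cM^\rho_\mu f(x,t)\ge\frac1{2R}\int\!\!\int_{t-R}^tf(x-(t-s)\omega,s)\,ds\,d\nu(\omega),\qquad 0<2R<\rho.
\end{equation}
If $f(\cdot,s)=0$ for all $s$ near $t$, it also shows that
\begin{equation}\label{eqslopeH}
\cH_\mu f(x,t)=\int\!\!\int_\R f(x-(t-s)\omega,s)\,\frac{ds}{t-s}\,d\nu(\omega).
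\end{equation}

Recall that in a Galton--Watson process every individual has, independently of the others, a random number of children with a fixed law.

\begin{lemma}\label{lemgw}
Let $Z_n$ be the size of the $n$-th generation of a Galton--Watson process with $Z_0=1$. Assume that the number of children is at most $\Lambda$, where $\Lambda\ge1$, and that its mean $m$ satisfies $m\le1$ and $m^J\ge1/2$. Put $Z=Z_0+\dots+Z_{J-1}$. Mark each of these $Z$ individuals independently with probability $\kappa\in(0,J^{-2}]$, and let $S$ be the number of marks. If an event $G$ satisfies
\begin{equation}\label{eqcriterion}
\E\big[(S+\kappa Z)\chi_G\big]\ge\tfrac12\kappa\,\E Z,
\end{equation}
then $\PP(G)\ge\kappa J/(80\Lambda)$.
\end{lemma}

\begin{proof}
Since $\E Z_n=m^n$, we have $J/2\le\E Z\le J$. The variance of the number of children is at most $\Lambda$, so conditioning on $Z_n$ gives
$$\E Z_{n+1}^2\le m^2\E Z_n^2+\Lambda\E Z_n\le \E Z_n^2+\Lambda.$$
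Thus $\E Z_n^2\le\Lambda J$ for $n<J$, and $\E Z^2\le\Lambda J^3$. Given the process, $S$ is binomial with parameters $Z$ and $\kappa$. Therefore
$$\E(S+\kappa Z)^2\le\kappa\,\E Z+4\kappa^2\E Z^2\le5\Lambda\kappa J.$$
By \eqref{eqcriterion} and the Cauchy--Schwarz inequality, $(\kappa J/4)^2\le5\Lambda\kappa J\,\PP(G)$.
\end{proof}

\section{Proofs of Theorems \ref{thmmain}, \ref{thmfinite} and \ref{thmblock}}

From now on $k\ge5$, and $q$ is an integer which is large in terms of $k$. Set
\begin{equation}\label{eqparam}
\begin{gathered}
Q=q^k,\qquad J=\lfloor q^{k/2}\rfloor,\qquad \tau_i=Q^{3(J-i)},\qquad R_i=16q^2\tau_i\quad(0\le i\le J),\\
W=R_0^2,\qquad\eta=W^{-3J-3},\qquad\lambda=q^{k-2}/512.
\end{gathered}
\end{equation}
Every $R_i$ divides $W$. Also
\begin{equation}\label{eqsizes}
\log (Q^J)\approx q^{k/2}\log q,\qquad N_q:=\log(1/\eta)\approx q^k\log q.
\end{equation}

We first choose the directions. Let $B=\{0,1,\dots,q-1\}^k$, so that $\#B=Q$. An element $a=(a_1,\dots,a_n)$ of $B^n$, $0\le n\le J$, is called a word, and $a|i$ is the word formed by its first $i$ digits. Define
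$$\omega_a=\sum_{l=1}^n(1+R_l^{-1})W^{-3l}a_l\in\R^k.$$
For $a\in B^n$ and $0\le i\le n$ we have
\begin{equation}\label{eqdigits}
|\omega_a-\omega_{a|i}|_\infty\le4qW^{-3i-3},\qquad W^{3i+3}\omega_{a|i}\in W^2\Z^k.
\end{equation}
Looking at the first digit where two words of the same length differ, one sees that their slopes $\omega_a$ are different.

For $a\in B^J$, let $\theta_a$ be the unit vector in the direction $(\omega_a,1)$, and let $C_a$ be the cap $\{\theta\in S^{d-1}:|\theta-\theta_a|\le\eta/10\}$. We call $\mu$ \emph{admissible} if
$$\mu=Q^{-J}\sum_{a\in B^J}\mu_a,$$
where each $\mu_a$ is a probability measure on $C_a$. Such a measure is supported in $\{\theta_d\ge1/2\}$. The image $\nu_a$ of $\mu_a$ under the slope map is supported in $\{|\omega-\omega_a|_\infty\le\eta\}$.

Next we define a random function. The intervals $[j\tau_i,(j+1)\tau_i)$, $j\in\Z$, are said to be of generation $i$. They are nested as $i$ varies, and $I_i(s)$ denotes the one containing $s$. To $y\in\R^k$ attach the label
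$$\ell_i(y)=\lfloor W^{3i-1}y\rfloor\ {\rm mod}\ W\ \in(\Z/W\Z)^k,$$
the integer part being taken in each coordinate. Let $\xi_{i,I,\ell}$ be independent random variables, uniformly distributed on $\R^k/\Z^k$, indexed by $1\le i\le J$, the intervals $I$ of generation $i$, and the labels $\ell$. Put
$$\psi_i(y,s)=\begin{cases}Q&\hbox{if }\ \|W^{3i}y+\xi_{i,I_i(s),\ell_i(y)}\|\le\frac1{2q},\\0&\hbox{otherwise.}\end{cases}$$
The random functions $\psi_1,\dots,\psi_J$ are independent, and $\E\psi_i(y,s)=1$ at every point. Finally, let
$$\Sigma=\bigcup_{b=0}^{\tau_0-1}[b,b+\eta),\qquad f(y,s)=\eta^{-1}\chi_{[-1,2]^k}(y)\,\chi_\Sigma(s)\prod_{i=1}^J\psi_i(y,s).$$
Then $0\le f\le\eta^{-2}$ and $\E\|f\|_{L^1}=3^k\tau_0$.

Let $D=[0,1]^k\times[0,\tau_0)$. We will prove in Sections 4 and 5 that, for every admissible $\mu$,
\begin{equation}\label{eqkeyM}
\E\,\big|\{z\in D:\,\cM^{\tau_0}_\mu f(z)>\lambda\}\big|\gtrsim q^{-k/2}\tau_0
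\end{equation}
and
\begin{equation}\label{eqkeyH}
\E\,\big|\{z\in D:\,|\cH_\mu f(z)|>\lambda\}\big|\gtrsim q^{-k/2}\tau_0.
\end{equation}
Compare these expectations with $\E\|f\|_{L^1}$. It follows that, for each of the operators $\mathcal T=\cM^{\tau_0}_\mu$ and $\mathcal T=\cH_\mu$, some realization of $f$ satisfies
\begin{equation}\label{eqtest}
\big|\{z\in D:\,|\mathcal Tf(z)|>\lambda\}\big|\gtrsim q^{-k/2}\|f\|_{L^1}>0.
\end{equation}
In particular,
\begin{equation}\label{eqnorm}
\|\mathcal T\|_{L^1\to L^{1,\infty}}\gtrsim q^{k/2-2}.
\end{equation}

\medskip

{\it Proof of Theorem \ref{thmfinite}.} Take the largest $q$ with $Q^J\le K$. By \eqref{eqsizes}, $q^{k/2}\approx\log K/\log\log K$. Let $V=\{\theta_a:a\in B^J\}$, and apply \eqref{eqnorm} with $\mu_a$ the unit mass at $\theta_a$. Since $q^{k/2-2}=(q^{k/2})^{1-4/k}$, the theorem follows.\qed

\medskip

In the other two proofs, $\mu_a$ is the normalized surface measure on $C_a$, and $w_q$ is the density of the resulting measure $\mu$.

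\medskip

{\it Proof of Theorem \ref{thmblock}.} For $n\ge n_0$, with $n_0$ large, let $q_n=2^n$, and let $K_n$ be the corresponding value of $Q^J$. Put
$$\Omega=\sum_{n\ge n_0}e_nw_{q_n},\qquad e_n=n^{-2}(\log K_n)^{-\gamma}.$$
The $n$-th term consists of $K_n$ normalized caps, each with coefficient $e_n/K_n$. Since $\log({\rm e}+K_n/e_n)\lesssim\log K_n$, condition \eqref{eqblock} holds. By Lemma \ref{lemcompare}, \eqref{eqnorm} and \eqref{eqsizes},
$$\|M_\Omega\|_{L^1\to L^{1,\infty}}\gtrsim n^{-2}(q_n^{k/2}\log q_n)^{-\gamma}q_n^{k/2-2}$$
for every $n$. The right side is unbounded because $\gamma<1-4/k$.\qed

\medskip

{\it Proof of Theorem \ref{thmmain}.} Let $\Omega_q(\theta)=w_q(\theta)-w_q(-\theta)$. This kernel is odd and nonnegative on the upper hemisphere, with $\|\Omega_q\|_{L^1}=2$ and $\|\Omega_q\|_{L^\infty}\lesssim\eta^{-k}$. Its Luxemburg norm in $L(\log L)^\beta$ is therefore $O(N_q^\beta)$. By \eqref{eqsizes} and the hypothesis $\alpha+\beta<1/2-2/k$, there is an $\varepsilon>0$ such that
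\begin{equation}\label{eqgain}
N_q^{\alpha+\beta}\le q^{k/2-2-\varepsilon}\quad\hbox{for all large }q.
\end{equation}
Let $q_n=2^n$ and
$$\Omega^0=\sum_{n\ge n_0}n^{-2}N_{q_n}^{-\beta}\Omega_{q_n}\in L(\log L)^\beta(S^{d-1}).$$
Let $\mathcal X$ be the set of real odd $\Omega\in L(\log L)^\beta(S^{d-1})$ such that $\Omega\ge\Omega^0$ on the upper hemisphere. It is a nonempty closed subset of a Banach space. We show that every $\Omega\in\mathcal X$ has the required properties concerning $M_\Omega$, and that some $\Omega\in\mathcal X$ has the one concerning $T_\Omega$.

Let $f_n$ be the function in \eqref{eqtest} for $\cM_\mu^{\tau_0}$ and $q=q_n$, and let $O_n$ be the set on the left of \eqref{eqtest}. After a dilation of the variable, which preserves $|O_n|/\|f_n\|_{L^1}$, we may assume that $O_n$ and the support of $f_n$ lie in $[-\frac12,\frac12]^d$ and that $\cM_\mu^{1/n}f_n>\lambda$ on $O_n$. Put $g_n=n^3N_{q_n}^\beta q_n^{2-k}f_n$; for large $n_0$ we have $g_n\le f_n$. By Lemma \ref{lemcompare}, for every $\Omega\in\mathcal X$,
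\begin{equation}\label{eqlarge}
M_\Omega^{1/n}g_n\gtrsim n\quad\hbox{on }O_n.
\end{equation}
On the other hand, \eqref{eqtest} and \eqref{eqgain} give
$$\int\Phi_\alpha(g_n)\lesssim n^3N_{q_n}^{\alpha+\beta}q_n^{2-k}\|f_n\|_{L^1}\lesssim n^3q_n^{-\varepsilon}|O_n|.$$
Choose points $z_{n,j}$, $1\le j\le\lceil|O_n|^{-1}\rceil$, independently and uniformly in $[-2,2]^d$. A fixed $z\in[-1,1]^d$ lies in $z_{n,j}+O_n$ with probability $4^{-d}|O_n|$, and the sum of these probabilities diverges. By the Borel--Cantelli lemma and Fubini's theorem, the points can be fixed so that almost every $z\in[-1,1]^d$ lies in infinitely many of these sets. The function $F=\sup_{n,j}g_n(\cdot-z_{n,j})$ has compact support, and
$$\int\Phi_\alpha(F)\lesssim\sum_nn^3q_n^{-\varepsilon}<\infty.$$
Now (ii) follows from \eqref{eqlarge}. If $M_\Omega$ satisfied \eqref{eqweak}, monotone convergence would extend that inequality to $F$, and $M_\Omega F$ would be finite almost everywhere. So $M_\Omega$ is not of weak type $L(\log L)^\alpha$.

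Suppose finally that $T_\Omega$ satisfies \eqref{eqweak} for every $\Omega\in\mathcal X$. Let $\mathcal X_j$ be the set of those $\Omega\in\mathcal X$ for which it holds with $C=j$. For odd kernels $\|T_\Omega\|_{L^2\to L^2}\lesssim\|\Omega\|_{L^1}$, so Fatou's lemma shows that $\mathcal X_j$ is closed. By Baire's theorem, some $\mathcal X_j$ contains a neighborhood in $\mathcal X$ of some kernel $\Omega^1$. Hence there is a $c>0$ such that $\Omega^1+cN_q^{-\beta}\Omega_q\in\mathcal X_j$ for all large $q$. Subtracting $T_{\Omega^1}$ and using Lemma \ref{lemcompare}, we obtain
$$\big|\{cN_q^{-\beta}|\cH_\mu f|>2u\}\big|\le2j\int\Phi_\alpha(|f|/u).$$
Take $f$ from \eqref{eqtest} for $\cH_\mu$, and $u=cN_q^{-\beta}\lambda/2$. For large $q$ we have $u\ge1$, and thus
$$q^{-k/2}\|f\|_{L^1}\lesssim_{c,j}N_q^{\alpha+\beta}q^{2-k}\|f\|_{L^1}.$$
This contradicts \eqref{eqgain}, and the proof is complete.\qed

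\section{Proof of inequality (\ref{eqkeyM})}

We call $(x,t)\in D$ a \emph{good point} if the following conditions hold for all $1\le i\le J$.
\begin{itemize}
\item[(G1)] $\|t\|>\eta$, and $t-4R_i\in I_{i-1}(t)$.
\item[(G2)] At most $8$ integers $j\in[1,q)$ satisfy $\|jt\|\le1/q$.
\item[(G3)] $\|tW^{3i-2}(\omega_a-\omega_{a'})\|\ge1/W$ for all distinct $a,a'\in B^{i-1}$.
\item[(G4)] For all $a\in B^{i-1}$, every coordinate of $W^{3i-1}(x-t\omega_a)$ is at distance greater than $1/R_0$ from $\Z$.
\end{itemize}
These conditions do not involve the random variables.

\begin{lemma}\label{lemgood}
The set of good points has measure at least $\tau_0/2$.
\end{lemma}

\begin{proof}
We estimate the proportion of $D$ on which each condition fails. For (G1) it is at most $2\eta+64Jq^2Q^{-3}$. The average over $t$ of the number of integers counted in (G2) is at most $2$, so (G2) fails on a proportion at most $2/9$. By \eqref{eqdigits}, the vector $W^{3i-2}(\omega_a-\omega_{a'})$ in (G3) is a nonzero element of $\Z^k$. Hence (G3) fails on a proportion at most $2JQ^{2J}/W$. Integrating first in $x$, we see that (G4) fails on a proportion at most $2kJQ^J/R_0$. Since $W\ge R_0\ge Q^{3J}$, the total is $2/9+o(1)$ as $q\to\infty$.
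\end{proof}

For the rest of the paper we fix a good point $(x,t)$. For $a\in B^{i-1}$ and an interval $I$ of generation $i$, define
$$U_{a,I}=W^{3i}(x-t\omega_a)+\xi_{i,I,\ell_i(x-t\omega_a)}\ \in\R^k/\Z^k.$$
The next lemma describes $f$ on all the relevant lines through $(x,t)$ in terms of these variables.

\begin{lemma}\label{lemlines}
The variables $U_{a,I}$ are independent and uniformly distributed. Moreover, let $a\in B^J$, $|\omega-\omega_a|_\infty\le\eta$ and $s\in\Sigma$, and put $b=\lfloor s\rfloor$ and $y=x-(t-s)\omega$. Then $y\in[-1,2]^k$, and $\psi_i(y,s)=Q$ if and only if
\begin{equation}\label{eqhit}
\Big\|U_{a|(i-1),\,I_i(s)}-\Big(t+\frac{t-b}{R_i}\Big)a_i+e_i\Big\|\le\frac1{2q}.
\end{equation}
Here $e_i=e_i(a,\omega,s)$ is not random, and $|e_i|_\infty\le W^{-2}$.
\end{lemma}

\begin{proof}
Suppose that two distinct words $a,a'\in B^{i-1}$ had $\ell_i(x-t\omega_a)=\ell_i(x-t\omega_{a'})$. Then
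$$tW^{3i-1}(\omega_a-\omega_{a'})\in W\Z^k+(-1,1)^k,$$
contrary to (G3). So the $U_{a,I}$ are translates of distinct variables $\xi_{i,I,\ell}$, which proves the first assertion.

Now let $a,\omega,s$ be as in the statement. By \eqref{eqdigits}, $|\omega|_\infty\le W^{-2}$. Since $|t-s|\le\tau_0$, it follows that $y\in[-1,2]^k$. Define
$$e_i=W^{3i}\big((s-b)\omega-(t-b)(\omega-\omega_{a|i})\big).$$
Then $|e_i|_\infty\le W^{-3}(1+\tau_0+4q\tau_0)\le W^{-2}$, again by \eqref{eqdigits}, and
\begin{equation}\label{eqexpand}
W^{3i}y=W^{3i}(x-t\omega_{a|(i-1)})+bW^{3i}\omega_{a|(i-1)}-(t-b)(1+R_i^{-1})a_i+e_i.
\end{equation}
The second term on the right belongs to $W^2\Z^k$. The last two terms together have maximum norm at most $2q\tau_0+1\le W/R_0$. Dividing \eqref{eqexpand} by $W$ and using (G4), we get
$$\ell_i(y)=\ell_i(x-t\omega_{a|(i-1)}).$$
Since $ba_i\in\Z^k$, reducing \eqref{eqexpand} modulo $\Z^k$ gives \eqref{eqhit}.
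\end{proof}

We say that a word $a\in B^n$, $0\le n<J$, is \emph{alive} if
\begin{equation}\label{eqalive}
\|U_{a|(l-1),\,I_l(t)}-ta_l\|\le\frac{1-Q^{-1}}{2q}\qquad\hbox{for }1\le l\le n.
\end{equation}
Denote this event by $A_a$; the empty word is always alive. By Lemma \ref{lemlines}, the living words form a Galton--Watson process. The number of children is distributed as
$$\#\Big\{c\in B:\ \|U-tc\|\le\frac{1-Q^{-1}}{2q}\Big\},$$
with $U$ uniform on $\R^k/\Z^k$. Its mean is $m=(1-Q^{-1})^k$, and $m^J\ge1-kJ/Q\ge1/2$. If $c$ and $c'$ are both counted, then $\|t(c-c')\|\le1/q$. By (G2), this leaves at most $17$ values for each coordinate of $c-c'$. So the number of children never exceeds $\Lambda=17^k$.

We next locate the place where the $i$-th digit comes into focus. Let $s_i$ be the number determined by
$$2R_i\le t-s_i<3R_i,\qquad t+\frac{t-s_i}{R_i}\in\Z,$$
and put $I_i^*=I_i(s_i)$. If $s\in I_i^*$, then $b=\lfloor s\rfloor\in I_i^*$ as well, and
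\begin{equation}\label{eqfocus}
R_i\le t-s\le t-b\le4R_i,\qquad\Big\|t+\frac{t-b}{R_i}\Big\|\le\frac{\tau_i}{R_i}=\frac1{16q^2}.
\end{equation}
In particular $I_i^*\ne I_i(t)$. By (G1), $I_i^*\subset I_{i-1}(t)\subset[0,\tau_0)$.

For $a\in B^{i-1}$, consider the event
$$E_a=\Big\{\|U_{a,I_i^*}\|\le\frac1{4q}\Big\},\qquad \PP(E_a)=\kappa:=(2q)^{-k}\le J^{-2}.$$
Because $I_i^*\ne I_i(t)$, these events are independent of each other and of the Galton--Watson process. Thus Lemma \ref{lemgw} applies to
$$Z=\sum_a\chi_{A_a},\qquad S=\sum_a\chi_{A_a\cap E_a},$$
where the sums run over all words of length less than $J$. Note that $\kappa J\approx q^{-k/2}$.

For $a\in B^{i-1}$, write $a'\succ a$ if $a'\in B^J$ and $a'|(i-1)=a$. Define
$$\Gamma_a=Q^{-J}\sum_{a'\succ a}\int\!\!\int_{I_i^*}f(x-(t-s)\omega,s)\,ds\,d\nu_{a'}(\omega).$$

\begin{lemma}\label{lemfocus}
For $1\le i\le J$ and $a\in B^{i-1}$, we have
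\begin{equation}\label{eqmean}
\E[\Gamma_a\chi_{A_a}]=\tau_i\,\PP(A_a)
\end{equation}
and
\begin{equation}\label{eqspike}
\PP\big(A_a\cap E_a\cap\{\Gamma_a\ge Q\tau_i/2\}\big)\ge\tfrac34\kappa\,\PP(A_a).
\end{equation}
\end{lemma}

\begin{proof}
Choose $s$ uniformly in $\Sigma\cap I_i^*$. Independently, choose $a'\succ a$ uniformly, and then $\omega$ according to $\nu_{a'}$. Let $\pi$ be the law of $(y,s)=(x-(t-s)\omega,s)$; it does not depend on the variables $\xi$. There are $Q^{J-i+1}$ words $a'\succ a$, and $|\Sigma\cap I_i^*|=\eta\tau_i$. Hence
$$\Gamma_a=\tau_iQ^{1-i}\int\prod_{l=1}^J\psi_l\,d\pi.$$

Let $l<i$ and $s\in\Sigma\cap I_i^*$. Then $I_l(s)=I_l(t)$, and by \eqref{eqfocus},
$$\Big|\frac{t-b}{R_l}a_l\Big|_\infty+|e_l|_\infty\le4qQ^{-3}+W^{-2}\le\frac1{2qQ}.$$
Comparing \eqref{eqalive} with \eqref{eqhit}, we find that on $A_a$ we have $\psi_l=Q$ almost everywhere with respect to $\pi$. Therefore
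$$\Gamma_a=\tau_i\int\prod_{l\ge i}\psi_l\,d\pi\quad\hbox{on }A_a.$$
The event $A_a$ depends only on generations before $i$. The $\psi_l$ with $l\ge i$ are independent of these and of each other, and have mean one. This proves \eqref{eqmean}.

On $E_a$, by \eqref{eqfocus}, the left side of \eqref{eqhit} for the word $a'$ is at most
$$\frac1{4q}+\frac{q}{16q^2}+W^{-2}\le\frac1{2q},$$
whatever the digit $a'_i$ is. So $\psi_i=Q$ almost everywhere with respect to $\pi$, and
$$\Gamma_a=Q\tau_iY\quad\hbox{on }A_a\cap E_a,\qquad\hbox{where }Y=\int\prod_{l>i}\psi_l\,d\pi.$$
The variable $Y$ is independent of $A_a\cap E_a$, and $\E Y=1$.

To estimate its variance, take two points $(y,s)$ and $(y',s')$. The expectation of $\psi_l(y,s)\psi_l(y',s')$ is always at most $Q$, and it equals $1$ if $I_l(s)\ne I_l(s')$. Consequently
$$\E\prod_{l>i}\psi_l(y,s)\psi_l(y',s')\le Q^h,$$
where $h$ is the number of $l\in(i,J]$ with $I_l(s)=I_l(s')$. For $1\le j\le J-i$, the set where $h\ge j$ has $\pi\times\pi$ measure $\tau_{i+j}/\tau_i=Q^{-3j}$. It follows that
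$$\E Y^2\le1+\sum_{j\ge1}Q^{-2j}\le1+2Q^{-2}.$$
Chebyshev's inequality gives $\PP(Y<1/2)\le8Q^{-2}\le1/4$. Since $\PP(A_a\cap E_a)=\kappa\PP(A_a)$, this proves \eqref{eqspike}.
\end{proof}

{\it Proof of the inequality \eqref{eqkeyM}.} Let $G=\{\cM_\mu^{\tau_0}f(x,t)>\lambda\}$, and let $a\in B^{i-1}$. We have $8R_i<\tau_0$ and $I_i^*\subset[t-4R_i,t]$. Thus \eqref{eqslopeM}, with $R=4R_i$, gives
$$\cM_\mu^{\tau_0}f(x,t)\ge\frac{\Gamma_a}{8R_i}.$$
If $\Gamma_a\ge Q\tau_i/2$, the right side is at least $Q/(256q^2)=2\lambda$. By \eqref{eqspike},
$$\PP(A_a\cap E_a\cap G)\ge\tfrac34\kappa\,\PP(A_a).$$
Summing over $a$, we get $\E[S\chi_G]\ge\frac34\kappa\,\E Z$. Lemma \ref{lemgw} now yields $\PP(G)\gtrsim q^{-k/2}$. This holds at every good point, so \eqref{eqkeyM} follows from Lemma \ref{lemgood} and Fubini's theorem.\qed

\section{Proof of inequality (\ref{eqkeyH})}

We keep the good point $(x,t)$ and the notation of Section 4. The kernel of $\cH_\mu$ changes sign, so a focus could be cancelled by the other contributions. We will use the independence of $E_a$ from those contributions to show that this cannot happen too often.

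By (G1), $t$ is at positive distance from $\Sigma$, so \eqref{eqslopeH} applies. For $a\in B^{i-1}$, write
$$\cH_\mu f(x,t)=X_a+X'_a,$$
where
$$X_a=Q^{-J}\sum_{a'\succ a}\int\!\!\int_{I_i^*}f(x-(t-s)\omega,s)\,\frac{ds}{t-s}\,d\nu_{a'}(\omega).$$

\begin{lemma}\label{lemsplit}
The event $E_a$ is independent of the pair $(\chi_{A_a},X'_a)$. Moreover $X_a\ge0$, and
\begin{align}
\PP\big(A_a\cap E_a\cap\{X_a\ge4\lambda\}\big)&\ge\tfrac34\kappa\,\PP(A_a),\label{eqbig}\\
\PP\big(A_a\cap\{X_a\ge2\lambda\}\big)&\le\tfrac14\PP(A_a).\label{eqrare}
\end{align}
\end{lemma}

\begin{proof}
Consider the integrand in \eqref{eqslopeH} for a word $a'\in B^J$ and a time $s\in\Sigma$. By Lemma \ref{lemlines}, it is a function of the variables $U_{a'|(l-1),I_l(s)}$, $1\le l\le J$. The variable $U_{a,I_i^*}$ is among them only if $a'\succ a$ and $s\in I_i^*$, and these are exactly the terms collected in $X_a$. Hence $X_a'$ is a function of the remaining variables $U$. So is $\chi_{A_a}$, while $E_a$ depends on $U_{a,I_i^*}$ alone. This proves the independence.

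By \eqref{eqfocus},
$$0\le\frac{\Gamma_a}{4R_i}\le X_a\le\frac{\Gamma_a}{R_i}.$$
If $\Gamma_a\ge Q\tau_i/2$, then $X_a\ge Q/(128q^2)=4\lambda$, so \eqref{eqbig} follows from \eqref{eqspike}. By \eqref{eqmean} and Markov's inequality, the left side of \eqref{eqrare} is at most
$$\frac{\tau_i}{2\lambda R_i}\PP(A_a)=\frac{16}{Q}\PP(A_a)\le\frac14\PP(A_a).\qedhere$$
\end{proof}

{\it Proof of the inequality \eqref{eqkeyH}.} Let $G=\{|\cH_\mu f(x,t)|>\lambda\}$. Since $X_a\ge0$, we have the two inclusions
$$\{X_a\ge4\lambda\}\subset G\cup\{|X'_a|\ge3\lambda\},\qquad\{|X'_a|\ge3\lambda\}\subset G\cup\{X_a\ge2\lambda\}.$$
The first, together with \eqref{eqbig} and the independence in Lemma \ref{lemsplit}, gives
$$\tfrac34\kappa\,\PP(A_a)\le\PP(A_a\cap E_a\cap G)+\kappa\,\PP\big(A_a\cap\{|X'_a|\ge3\lambda\}\big).$$
The second, together with \eqref{eqrare}, gives
$$\PP\big(A_a\cap\{|X'_a|\ge3\lambda\}\big)\le\PP(A_a\cap G)+\tfrac14\PP(A_a).$$
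Combining the two, we obtain
$$\PP(A_a\cap E_a\cap G)+\kappa\,\PP(A_a\cap G)\ge\tfrac12\kappa\,\PP(A_a).$$
The sum of these inequalities over all words $a$ of length less than $J$ is precisely \eqref{eqcriterion}. By Lemma \ref{lemgw}, $\PP(G)\gtrsim q^{-k/2}$ at every good point. Lemma \ref{lemgood} and Fubini's theorem now give \eqref{eqkeyH}.\qed

\begin{thebibliography}{99}

\bibitem{bk} M. Bateman and N. H. Katz, Kakeya sets in Cantor directions, Math. Res. Lett. \textbf{15} (2008), 73-81.

\bibitem{bh} A. Bhojak, On sharpness of $L\log L$ criterion for weak type $(1,1)$ boundedness of rough operators, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 1205-1213.

\bibitem{bm} Z. Buczolich and R. D. Mauldin, Divergent square averages, Ann. of Math. \textbf{171} (2010), 1479-1530.

\bibitem{cz} A. P. Calder\'on and A. Zygmund, On singular integrals, Amer. J. Math. \textbf{78} (1956), 289-309.

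\bibitem{cj} Y. Chen and Z. Ji, Hausdorff--Choquet angular spaces and weak-type $(1,1)$ bounds for rough maximal operators, arXiv:2609.03785.

\bibitem{chr} M. Christ, Weak type $(1,1)$ bounds for rough operators, Ann. of Math. \textbf{128} (1988), 19-42.

\bibitem{crf} M. Christ and J. L. Rubio de Francia, Weak type $(1,1)$ bounds for rough operators, II, Invent. Math. \textbf{93} (1988), 225-237.

\bibitem{fef} R. Fefferman, A theory of entropy in Fourier analysis, Adv. Math. \textbf{30} (1978), 171-201.

\bibitem{gs} L. Grafakos and A. Stefanov, Convolution Calder\'on--Zygmund singular integral operators with rough kernels, in Analysis of Divergence, Birkh\"auser, Boston, 1999, 119-143.

\bibitem{hof} S. Hofmann, Weak $(1,1)$ boundedness of singular integrals with nonsmooth kernel, Proc. Amer. Math. Soc. \textbf{103} (1988), 260-264.

\bibitem{ht} G. Hu and X. Tao, An endpoint estimate for the commutators of singular integral operators with rough kernels, Potential Anal. \textbf{58} (2023), 241-262.

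\bibitem{lx} X. Lai and L. Xu, Weak type $(1,1)$ bound criterion for maximal truncated singular integral operators with rough kernels, arXiv:2610.15820.

\bibitem{linxue} S. Lin and Q. Xue, Weak endpoint estimate for commutators of rough maximal singular integral operators, arXiv:2609.34311.

\bibitem{ps} Y. Peres and B. Solomyak, How likely is Buffon's needle to fall near a planar Cantor set?, Pacific J. Math. \textbf{204} (2002), 473-496.

\bibitem{se} A. Seeger, Singular integral operators with rough convolution kernels, J. Amer. Math. Soc. \textbf{9} (1996), 95-105.

\bibitem{stw} A. Seeger, T. Tao and J. Wright, Singular maximal functions and Radon transforms near $L^1$, Amer. J. Math. \textbf{126} (2004), 607-647.

\bibitem{ss} P. Sj\"ogren and F. Soria, Rough maximal functions and rough singular integral operators applied to integrable radial functions, Rev. Mat. Iberoam. \textbf{13} (1997), 1-18.

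\bibitem{st61} E. M. Stein, On limits of sequences of operators, Ann. of Math. \textbf{74} (1961), 140-170.

\bibitem{st93} E. M. Stein, Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals, Princeton Univ. Press, Princeton, 1993.

\bibitem{sw} E. M. Stein and N. J. Weiss, On the convergence of Poisson integrals, Trans. Amer. Math. Soc. \textbf{140} (1969), 35-54.

\end{thebibliography}

\end{document}
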